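\documentclass[11pt,reqno]{amsart}
\usepackage{geometry,amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\K}{\mathbb K}
\newcommand{\V}{\mathbf V}
\newcommand{\vac}{\mathbf 1}
\newcommand{\bx}{\mathbf x}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\eps}{\epsilon}
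\newcommand{\sslash}{\mathbin{/\mkern-5mu/}}
\newcommand{\ssslash}{\mathbin{/\mkern-5mu/\mkern-5mu/}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\pol}{pol}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}

\title{Associated Varieties of Chiral Hamiltonian Reductions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Higgs branch conjecture of Arakawa, Dai and Song: the BRST reduction of an anomaly-free $\beta\gamma$--$bc$ system satisfying their geometric hypotheses is finitely strongly generated, and its associated variety is the corresponding Hamiltonian reduction. In particular, it is quasi-lisse. Two of their four hypotheses are unnecessary, and the other two can be weakened. The result applies to the chiral algebra of $\mathcal N=4$ super Yang--Mills theory with arbitrary gauge group and to a large class of quiver gauge theories. The proof combines a general criterion for finite strong generation with reduction modulo $p$.
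\end{abstract}
\maketitle

\section{Introduction}

The associated variety of a vertex algebra is often easy to predict. For a vertex algebra defined by cohomology, the prediction is hard to confirm, because Zhu's $C_2$-algebra does not commute with cohomology. Even its finite generation is in doubt. In this paper, we determine the associated varieties of chiral Hamiltonian reductions by reductive groups, without finding generators or relations.

Let $G$ be a connected reductive group, and let $W_0,W_1$ be finite-dimensional $G$-modules such that
\begin{equation}\label{eq:anomaly}
\tr_{W_0}(\xi\xi')-\tr_{W_1}(\xi\xi')=\kappa_\g(\xi,\xi'),\qquad \xi,\xi'\in\g,
\end{equation}
where $\kappa_\g$ is the Killing form. Let $\cA$ be the tensor product of the $\beta\gamma$ system of $W_0$ and the $bc$ system of $W_1$, and consider the full relative BRST cohomology
\[
\V=H^{\infty/2+\bullet}(\widehat\g_{-\kappa_\g},\g,\cA).
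\]
This is the boundary vertex algebra of a three-dimensional $\mathcal N=4$ gauge theory \cite{CG}. When $W_1=0$, it is also the chiral algebra of a four-dimensional $\mathcal N=2$ theory \cite{BLLPRR}. The Higgs branch conjecture \cite{BR,BF} predicts that $\V$ is quasi-lisse \cite{AK}, with
\begin{equation}\label{eq:higgs}
X_\V\cong T^*W_0\ssslash_0G:=\bigl(\mu^{-1}(0)\sslash G\bigr)_{\mathrm{red}},
\end{equation}
where $\mu$ is the moment map.

Arakawa, Dai and Song state this as \cite[Conjecture 5.19]{ADS} under four hypotheses. Their (A1) and (A2) say that $G$ acts freely, with closed orbits, on a dense open subset of $W_0$. Their (A3) is a codimension bound, and (A4) is an affinization property. They show that the right-hand side of \eqref{eq:higgs} embeds in $X_\V$. They obtain equality for three families attached to the standard representations of $SL_n$, $Sp_{2n}$ and $SO_n$, using classical invariant theory and explicit relations. The hypertoric case is due to Arakawa, Ferrari and M\"oller \cite{AFM}, and the analogous statement for finite-group orbifolds to Riesen \cite{R}.

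We prove the conjecture in general. Let $H$ be the stabilizer of a generic point of $W_0$, with Lie algebra $\h$, and assume:
\begin{enumerate}[label=(B\arabic*)]
\item\label{B1} $H$ acts trivially on $W_1$ and on $\h$;
\item\label{B2} either (a) generic $G$-orbits in $W_0$ are closed, or (b) $H$ is finite and $\mu^{-1}(0)$ is irreducible.
\end{enumerate}
Then \emph{$\V$ is simple and finitely strongly generated, and \eqref{eq:higgs} holds} (Theorem~\ref{th:main}). Hypotheses (A1) and (A2) amount to case (a) with $H=1$. We do not need (A3), (A4), or the linear trace condition of \cite{ADS}. In case (a), condition \ref{B1} is automatic when $H$ is connected.

The proof has two parts. The first is a \emph{Finite Generation Theorem} (Theorem~\ref{th:finite}): a self-dual vertex algebra that degenerates to a free field algebra is finitely strongly generated. Self-duality turns ideals of the $C_2$-algebra into solution spaces of differential equations in finitely many variables, and these satisfy a chain condition. The degeneration of $\V$ comes from a local model that extends the one in \cite[proof of Theorem 5.4]{ADS}. The idea of expanding a vertex algebra at a point of the Higgs branch appears in \cite{BMR}, and a general construction for finitely strongly generated vertex algebras is given in \cite{DGRZ}.

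The second part is arithmetic. A point $\chi\in X_\V$ gives a module with an irregular singularity, which survives reduction modulo almost every prime $p$. The $p$-center, in the sense of \cite{AW}, then determines a formal loop in $\mu^{-1}(0)$. After a gauge transformation that minimizes its pole, as in the theory of depth \cite{MP}, the leading coefficient of the loop recovers $\chi$. The errors are small because a monomial of weight $N$ containing no $p$-th power has only $O(\sqrt N)$ factors.

For $W_0=\g$ and $W_1=0$, we obtain the conjecture for $\mathcal N=4$ super Yang--Mills theory with any gauge group. In type $A$, a vertex algebra with the expected associated variety was constructed from Hilbert schemes in \cite{AKM}, and strong generation of the BRST algebra is treated in \cite{He}. Case (b) covers quiver gauge theories, for which closely related vertex algebras are studied in \cite{CSYZ}. We do not settle the physical conjecture for every Lagrangian theory. Matter that is not of cotangent type, such as that of the Higgsless theories of \cite{CDR}, and data violating \ref{B1} or \ref{B2} are not treated.

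Section~\ref{sec:prelim} collects preliminaries, and Section~\ref{sec:finite} proves the Finite Generation Theorem. Section~\ref{sec:local} constructs the local model and the degeneration of $\V$. Section~\ref{sec:modp} determines the associated variety, and Section~\ref{sec:applications} gives the applications.

Throughout, vertex algebras are superalgebras, and modules are weak modules: no grading is assumed.

\section{Vertex algebras, moderate maps, and free fields}\label{sec:prelim}

\subsection{Vertex algebras}
Over a commutative ring we use Borcherds' axioms, and write $T^{(j)}a=a_{(-j-1)}\vac$. The center $Z(V)$ consists of the $\zeta$ with $a_{(n)}\zeta=0$ for all $a\in V$ and $n\geq0$. The product $\zeta\cdot a=\zeta_{(-1)}a$ makes $V$ a $Z(V)$-module on which all modes act linearly, and
\begin{equation}\label{eq:central}
(\zeta\cdot a)_{(n)}b=\sum_{i\geq0}T^{(i)}\zeta\cdot a_{(n+i)}b .
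\end{equation}
On every module, $Y(\zeta\cdot a,t)=Y(\zeta,t)Y(a,t)$. An even central element can be inverted in the ordinary sense.

Over $\C$, put $C_2(V)=V_{(-2)}V$ and $R_V=V/C_2(V)$. The associated variety $X_V$ is the reduced spectrum of $R_V$, and $V$ is \emph{finitely strongly generated} if $R_V$ is a finitely generated algebra.

\subsection{Self-duality}
Let $V=\bigoplus_{\Delta\in\frac12\Z_{\geq0}}V_\Delta$ be conformal, with $V_0=\C\vac$ and $\dim V_\Delta<\infty$. For homogeneous $a$, put $a_n=a_{(n+\Delta_a-1)}$. We call $V$ \emph{self-dual} if it has a nondegenerate invariant bilinear form \cite{FHL}. Thus distinct weight spaces are orthogonal, $(\vac,\vac)=1$, and
\begin{equation}\label{eq:invariant}
(a_nu,v)=\pm\,\mathrm i^{2\Delta_a}\sum_{j\geq0}\frac1{j!}\bigl(u,(L_1^ja)_{-n}v\bigr).
\end{equation}
The sign depends only on parities and is $+$ for even $a$. A self-dual vertex algebra is simple, since a proper ideal lies in the radical of the form.

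If $w\in C_2(V)^\perp$, then \eqref{eq:invariant} gives
\begin{equation}\label{eq:whittaker}
a_nw=0\quad(n>\Delta_a),\qquad
(a_{\Delta_a}w,v)=\pm\,\mathrm i^{2\Delta_a}(w,a_{(-1)}v).
\end{equation}

\subsection{Moderate maps}
Write $a_{[j]}=a_{(-1-j)}$ for the coefficient of $z^j$ in $a(z)$. A \emph{word} in a subset $\Sigma\subset V$ is an expression
\[
u=a^1_{[j_1]}\cdots a^\ell_{[j_\ell]}\vac,\qquad a^i\in\Sigma,\quad j_i\in\Z .
\]
Its \emph{length} is $\ell$ and its \emph{depth} is $\sum j_i$. For a Laurent or Puiseux series in $t$, let $\pol$ denote minus its least exponent, with $\pol0=-\infty$.

\begin{definition}
A linear map $\Psi$ from $V$ to a space of Puiseux series is \emph{moderate} if, for every finite $\Sigma\subset V$, there is a constant $A$ such that
\[
\pol\Psi(u)\leq j+A\ell
\]
for all words $u$ in $\Sigma$ of length $\ell$ and depth $j$.
\end{definition}

\begin{lemma}\label{lem:moderate}
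\begin{enumerate}[label=\textup{(\arabic*)}]
\item Let $V$ be graded, and let $m$ be a vector in a $V$-module with $a_nm=0$ for all homogeneous $a$ and all $n>\Delta_a$. Then $u\mapsto Y(u,t)m$ is moderate.
\item If $\Psi$ is moderate and $e$ is a linear functional on a nonnegatively graded vertex algebra, then $e\otimes\Psi$ is moderate.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) We have $a^1_{n_1}\cdots a^\ell_{n_\ell}m=0$ whenever $\sum n_i>\sum\Delta_{a^i}$. Indeed, some $n_i$ exceeds $\Delta_{a^i}$. Moving that factor to the right produces shorter products satisfying the same inequality, and we conclude by induction. By the iterate formula, a word $u$ in $a^1,\dots,a^\ell$ therefore satisfies $u_nm=0$ for $n>\sum\Delta_{a^i}$. If its depth is $j$, its weight is $j+\sum\Delta_{a^i}$. Hence $\pol Y(u,t)m\leq j+2\sum\Delta_{a^i}$.

(2) A word of length $\ell$ and depth $j$ in pure tensors is a sum of tensor products of words of length $\ell$ and depths $j'$ and $j-j'$. By the grading, the first factor vanishes unless $j'\geq-A\ell$, for a constant $A$ depending only on $\Sigma$.
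\end{proof}

\subsection{Modules over free field algebras}
A \emph{free field algebra} is a tensor product of a $\beta\gamma$ system, a $bc$ system $\cE(W)$, and a symplectic fermion algebra $SF(W')$, all of finite rank. Here $SF(W')\subset\cE(W')$ is generated by $b$ and $\partial c$. Its form over a subring $\Lambda\subset\C$ is spanned by the monomials in the negative modes of the standard generators.

\begin{lemma}\label{lem:free}
Let $\cF$ be a free field algebra.
\begin{enumerate}[label=\textup{(\arabic*)}]
\item Every cyclic $\cF$-module is Noetherian.
\item Let $\Lambda$ be a localization of the ring of integers of a number field. Every cyclic $\cF_\Lambda$-module becomes torsion-free over $\Lambda$ after inverting one nonzero integer.
\end{enumerate}
\end{lemma}
\begin{proof}
Give the $\beta\gamma$ and $bc$ generators weight $\frac12$, and the symplectic fermions weight $1$. Let $m$ generate $M$, and choose $r\geq1$ with $y_nm=0$ for all generators $y$ and $n>r$. The modes $y_n$ with $|n|\leq r$ generate a Noetherian algebra $\mathsf D$. Let $\mathsf P$ be the free supercommutative algebra on the $y_n$ with $n<-r$. There is a surjection of modules
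\begin{equation}\label{eq:kashiwara}
\mathsf P\otimes\mathsf Dm\longrightarrow M .
\end{equation}
Over a field of characteristic zero, the $y_n$ with $n>r$ span the partial derivatives of $\mathsf P$. Every submodule of the left-hand side is therefore $\mathsf P\otimes N$ for a $\mathsf D$-submodule $N\subset\mathsf Dm$. Hence \eqref{eq:kashiwara} is bijective, and (1) follows.

Over $\Lambda$, the torsion submodule of $\mathsf Dm$ is finitely generated over $\mathsf D$, so one integer kills it. After inverting that integer, the source of \eqref{eq:kashiwara} is torsion-free and the kernel is torsion. This proves (2).
\end{proof}

\section{The Finite Generation Theorem}\label{sec:finite}

\begin{definition}
A \emph{free field degeneration} of $V$ is a vertex $\C[\eps]$-subalgebra $\cL\subset V[\eps^{\pm1}]$ such that $\cL[\eps^{-1}]=V[\eps^{\pm1}]$, $\bigcap_j\eps^j\cL=0$, and $\cL/\eps\cL$ is a free field algebra. No compatibility with gradings is required.
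\end{definition}

\begin{theorem}\label{th:finite}
A self-dual vertex algebra with a free field degeneration is finitely strongly generated.
\end{theorem}
\begin{proof}
Since $R_V$ is connected and graded, it suffices to prove the ascending chain condition for its homogeneous ideals. We regard these as subspaces of $V$ containing $C_2(V)$.

Put $R^\vee=C_2(V)^\perp$, and let $M\subset\Hom_\C(R^\vee,V[\eps^{\pm1}])$ be generated under the modes of $\cL$ by the inclusion $\iota$. By \eqref{eq:whittaker}, every field is truncated on $\iota$, so $M$ is an $\cL$-module. By Lemma~\ref{lem:free}, $M/\eps M$ is Noetherian.

To a homogeneous ideal $\mathfrak a$ attach the submodule
\[
N(\mathfrak a)=\{\varphi\in M\mid\varphi(\mathfrak a^\perp)=0\}.
\]
It increases with $\mathfrak a$, and $N(\mathfrak a)\cap\eps M=\eps N(\mathfrak a)$. It is enough to show that $\mathfrak a=\mathfrak b$ whenever $\mathfrak a\subset\mathfrak b$ and the submodules $N(\mathfrak a),N(\mathfrak b)$ have the same image in $M/\eps M$.

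In this situation $N(\mathfrak b)=N(\mathfrak a)+\eps N(\mathfrak b)$, so $N(\mathfrak b)\subset N(\mathfrak a)+\eps^jM$ for all $j$. Let $w\in\mathfrak a^\perp$, and choose $r$ with $w\in\eps^{-r}\cL$. Then
\[
\varphi(w)\in\bigcap_j\eps^{j-r}\cL=0\qquad\text{for all }\varphi\in N(\mathfrak b).
\]
For homogeneous $b\in\mathfrak b$ and large $s$, \eqref{eq:whittaker} shows that $\eps^sb_{\Delta_b}\iota\in N(\mathfrak b)$. Thus $b_{\Delta_b}w=0$, and pairing with $\vac$ gives $(w,b)=0$. Hence $\mathfrak b\subset\mathfrak a^{\perp\perp}=\mathfrak a$.
\end{proof}

\section{Chiral Hamiltonian reduction and its local model}\label{sec:local}

\subsection{The BRST complex}
Assume \eqref{eq:anomaly}. Denote the generators of $\cA$ by $\beta,\gamma,\psi^*,\psi$, the currents by $J^\xi$, and the ghosts by $b,c$. We use the signs of \cite[Section 5.1]{ADS}. The absolute complex is $C=\cA\otimes\cE(\g)$, with differential $d$, and $\V$ is the cohomology of the relative subcomplex $(\cA\otimes SF(\g))^G$. The nonnegative modes of $\widehat J^\xi=db^\xi$ integrate to an action of $G[[z]]$ on $C$.

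Unless otherwise specified, \emph{weight} refers to the conformal structure in which $\beta,\gamma,\psi^*,\psi$ have weight $\frac12$, and $b,c$ have weights $1,0$. The currents are primary for it, so its conformal vector is a relative cocycle. We also use the \emph{$L$-weight}, in which $\beta,\psi^*,b$ have weight $1$ and $\gamma,\psi,c$ have weight $0$. The \emph{fermion number} counts $\psi$ with sign $+$ and $\psi^*$ with sign $-$. The differential preserves all three gradings.

Identify $P=\cO(T^*W_0)$ with the polynomials in undifferentiated $\beta,\gamma$, and let $I_0\subset P$ be the moment-map ideal. Write $u\mapsto\bar u$ for the projection $C\to P$ along the other monomials. It factors through an algebra homomorphism $R_C\to P$, which is Poisson on the even part, and it sends coboundaries into $I_0$. It therefore induces a Poisson homomorphism
\begin{equation}\label{eq:symbol}
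(R_\V)_{\mathrm{red}}\longrightarrow\cO(T^*W_0\ssslash_0G).
\end{equation}

\begin{theorem}\label{th:main}
Assume \eqref{eq:anomaly}, \ref{B1} and \ref{B2}. Then:
\begin{enumerate}[label=\textup{(\arabic*)}]
\item $\V$ is simple and finitely strongly generated. If $H$ is finite, it is concentrated in cohomological degree zero.
\item The map \eqref{eq:symbol} is an isomorphism. In particular, $\V$ is quasi-lisse.
\end{enumerate}
\end{theorem}
We prove (1) in this section and (2) in the next. The last assertion uses Losev's result that $T^*W_0\ssslash_0G$ has finitely many symplectic leaves; see \cite[Section 5.12]{ADS}.

\subsection{Duality and harmonic cocycles}
The following is the usual Poincar\'e duality for relative semi-infinite cohomology; compare \cite{FGZ,BG}.
\begin{lemma}\label{lem:selfdual}
The vertex algebra $\V$ is self-dual, hence simple.
\end{lemma}
\begin{proof}
The free field algebra $\cA\otimes SF(\g)$ is self-dual and its form is $G$-invariant, so the relative complex is self-dual. For $u,v$ of weight $\Delta$, \eqref{eq:invariant} gives
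\[
(u,v)\vac=\pm\,\mathrm i^{2\Delta}\sum_j\frac1{j!}(L_1^ju)_\Delta v .
\]
Since $d$ is a derivation commuting with $L_1$, we obtain $(du,v)=\pm(u,dv)$. The weight spaces are finite-dimensional, so the induced form on cohomology is nondegenerate.
\end{proof}

Let $P^{\mathrm{har}}\subset P$ be the common kernel of the operators $J^\xi_{(1)}$. For a suitable positive-definite Hermitian form on $P$, their adjoints are the multiplications by components of $\mu$; see \cite[proof of Theorem 5.18]{ADS}. Hence
\begin{equation}\label{eq:harmonic}
P=P^{\mathrm{har}}\oplus I_0 .
\end{equation}
Invariant elements of $P^{\mathrm{har}}$ are killed by $\g[z]$, so they are relative cocycles. As in \cite{ADS}, this shows that \eqref{eq:symbol} is surjective. Likewise, invariant elements of $P^{\mathrm{har}}\otimes\langle\psi,\psi^*\rangle$, which are linear in the undifferentiated fermions, are relative cocycles.

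\subsection{Slices}
There is a nonzero semi-invariant $f\in\cO(W_0)$ such that generic orbits are closed in $U=\{f\neq0\}$. In case (a), take $f=1$. In case (b), we use Popov's criterion: a connected semisimple group acting linearly with reductive generic stabilizer has closed generic orbits \cite{PV}. It applies to $G'=[G,G]$. Let $f$ be the product of a set of generators of $\cO(W_0)^{G'}$ that are weight vectors for the torus $G/G'$. All orbits of this torus in $U\sslash G'$ are closed, so $f$ has the required property.

Put $X=U\sslash G$. We shall shrink $X$ by multiplying $f$ by further semi-invariants, which are invariants in case (a). By Luna's slice theorem \cite{Lu}, we may assume that $X$ is smooth with \'etale coordinates $q^1,\dots,q^r$, and that there is a smooth irreducible affine locally closed $S\subset U^H$, finite \'etale over $X$, with
\[
Z:=G/H\times S\cong U\times_XS .
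\]
The group $H$ is reductive, and $\h$ is abelian by \ref{B1}. Choose also a smooth irreducible affine locally closed $\Gamma\subset G$ that contains the identity $e$ and is \'etale over $G/H$.

For an affine variety $Z'$ \'etale over $W_0$, write $\cA(Z')$ and $C(Z')$ for the corresponding algebras of chiral differential operators. They are obtained from $\cA$ and $C$ by allowing functions in $\cO(Z')$ in place of polynomials in $\gamma$.

\subsection{The local model}
\begin{proposition}\label{prop:local}
There is a decomposition of $L$-graded vertex algebras
\[
C(\Gamma\times S)=\cG\otimes\cD^+,\qquad\cD^+=\cD_S\otimes\cE(W_1)\otimes\cE(\h),
\]
in which $d$ acts only on $\cG$, and $\cD_S$ is an algebra of chiral differential operators on $S$. Let $\ev\colon\cG\to\C$ be the projection onto the part $\cO(\Gamma)$ of $L$-weight and ghost number zero, followed by evaluation at $e$. Then
\[
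\rho=\ev\otimes\,\mathrm{id}\colon C(\Gamma\times S)\longrightarrow\cD^+
\]
kills coboundaries, and it induces a vertex algebra isomorphism from the relative cohomology of $C(Z)$ onto
\[
\cD=\cD_S\otimes\cE(W_1)\otimes SF(\h)\subset\cD^+ .
\]
\end{proposition}
\begin{proof}
\emph{Step 1: the fermions.} By \ref{B1}, the bundle $Z\times W_1$ has a $G$-invariant frame. The fermions $\tilde\psi,\tilde\psi^*$ written in this frame generate a copy of $\cE(W_1)$. They are killed by $J^\xi_{(0)}$ by invariance, and by the positive modes of $J^\xi$ for reasons of $L$-weight and fermion number. Thus $\cA(Z)=\cA'\otimes\cE(W_1)$, where the commutant $\cA'$ contains the currents. In $L$-weights zero and one, $\cA'_0=\cO(Z)$, and $\cA'_1$ is an extension of the vector fields by the one-forms on $Z$. For $a\in\cA_1'$, the mode $a_{(1)}$ acts on one-forms by contraction with the vector field of $a$.

\emph{Step 2: the vector fields.} We claim that $J^\xi_{(1)}\tau$ vanishes on $S$ for all $\xi\in\h$ and all $G$-invariant $\tau\in\cA'_1$. Only case (a) needs an argument. Let $\mathsf v$ be the vector field of $\tau$, viewed as a $W_0$-valued function. Since $\xi$ kills $W_1$ and every $s\in S$, the value at $s$ is
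\[
\pm\tr_{W_0}(\xi\circ D_s\mathsf v),
\]
where $D_s$ is the Jacobian. This is $\cO(S)$-linear in $\mathsf v$, because $\xi\mathsf v(s)=0$. We may therefore assume that $\mathsf v$ is an element of $P^G$ linear in $\beta$. If it is harmonic, the trace vanishes by definition. By \eqref{eq:harmonic}, it remains to treat $\mathsf v(x)=h(x)x$ with $h\colon W_0\to\g$ equivariant. For $\xi'\in\g$ we have $D_sh(\xi\xi's)=[[\xi,\xi'],h(s)]$, so the trace equals
\[
\tr_{W_0}(\xi h(s))-\kappa_\g(\xi,h(s))=\tr_{W_1}(\xi h(s))=0 .
\]
This proves the claim.

Choose invariant lifts $\tau_i\in\cA'_1$ of the vector fields $\partial/\partial q^i$ along $S$. By the claim, $\xi\mapsto J^\xi_{(1)}\tau_i$ is given by contraction with an invariant one-form. After subtracting this form, $\tau_i$ commutes with all currents. Then $\tau_{i(1)}\tau_j\in\cO(S)$, and $\tau_{i(0)}\tau_j$ is an invariant horizontal one-form, hence a one-form on $S$. Thus $\cO(S)$ and the $\tau_i$ generate an algebra $\cD_S$ of chiral differential operators on $S$. The algebra $\cD_S\otimes\cE(W_1)$ consists of relative cocycles, and it commutes with $\cO(\Gamma)$, the currents, and the ghosts.

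\emph{Step 3: the ghosts.} Let $g\colon\Gamma\to G$ be the inclusion, viewed as a matrix of functions. Let $\pr\colon\g\to\h$ be an $H$-equivariant projection. Define
\[
\eta=g^{-1}dg+g^{-1}cg,\qquad
\eta^+=\pr(g^{-1}\,\partial c\,g),\qquad
\eta^-_\xi=b^{\Ad_g\xi}\quad(\xi\in\h),
\]
where $d$ is still the BRST differential. From $\gamma=gs$ and $d\gamma=-c\gamma$, we see that $\eta$ is $\h$-valued. Since $dc=-c^2$, direct calculation gives $d\eta=-\eta^2=0$ and
\[
d(g^{-1}\partial g)=\partial\eta+[g^{-1}\partial g,\eta]-g^{-1}\partial c\,g .
\]
As $\pr[\g,\h]=0$, it follows that
\begin{equation}\label{eq:eta}
\partial\eta=\eta^++d\pr(g^{-1}\partial g).
\end{equation}

By \ref{B1}, the elements $\eta^\pm$ are defined on $Z$ and belong to the relative complex. By \eqref{eq:eta}, $\eta^+$ is closed. The relative cocycle $d\eta^-_\xi$ has $L$-weight one and ghost number zero, and it commutes with $\cD_S\otimes\cE(W_1)$. So it lies in $\cA'_1$. Its vector field is zero, since $\Ad_g\xi$ fixes $gs$. It is thus a one-form killed by all $J^{\xi'}_{(1)}$ and $\tau_{i(1)}$, and hence vanishes.

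We have $\eta^-_\xi(z)\eta(w)\sim\xi/(z-w)$, so $\eta^-$ and $\eta$ generate a copy of $\cE(\h)$ consisting of cocycles. This defines $\cD^+$; let $\cG$ be its commutant. A $bc$ subalgebra splits off as a tensor factor, so $\cG\otimes\cE(\h)$ is the commutant of $\cD_S\otimes\cE(W_1)$. It contains $\cO(\Gamma)$, the currents and the ghosts. Therefore $\cG\otimes\cD^+\to C(\Gamma\times S)$ is surjective. It is injective because $\cD^+$ is simple. Finally, $\ev\circ\,d=0$, since there is no vector of $L$-weight zero and ghost number $-1$.

\emph{Step 4: the cohomology.} Filter the relative complex of $Z$ by the number of factors $\beta,\psi^*,b$. The filtration is finite in each $L$-weight, and the associated graded is the classical BRST complex. The symbols of $\cD_S\otimes\cE(W_1)$ split off from it with zero differential. The other factor is the relative cochain complex of $(\g[z],\g)$, with coefficients in the Koszul complex of the moment map of $J_\infty T^*(G/H)$.

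The action map from $\g\otimes\cO_{G/H}$ to the tangent sheaf is onto, and its kernel is framed by the $\Ad_g\xi$ with $\xi\in\h$. The Koszul homology is therefore $\cO(J_\infty G/J_\infty H)\otimes\bigwedge[\partial^j\eta^-]$. By Shapiro's lemma, the cohomology of its first factor is the rational cohomology $H^\bullet(J_\infty H,\C)=\bigwedge[\partial^j\eta^+]$.

All the resulting generators are symbols of cocycles, so no further differentials occur. The relative cohomology thus has a PBW basis in the generators of $\cD_S\otimes\cE(W_1)$ and $\eta^\pm$. By \eqref{eq:eta}, each basis monomial is cohomologous in $C(\Gamma\times S)$ to the corresponding monomial of $1\otimes\cD$. This proves the last assertion.
\end{proof}

The modes of $\widehat J^\xi$ send cocycles to coboundaries. Since $G$ is connected, we obtain
\begin{equation}\label{eq:gauge}
\rho(gu)=\rho(u)\qquad\text{for }g\in G[[z]]\text{ and every cocycle }u\in C .
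\end{equation}

Let $\V_X$ be the relative cohomology of $C(U)$.
\begin{lemma}\label{lem:descent}
We have inclusions $\V\subset\V_X\subset\cD$. After shrinking $X$, there are finitely many $y^\alpha\in\V_X$, of $L$-weight at most one, such that
\[
\V_X=\bigoplus_{\mathsf m}\mathsf m\,\cO(X),\qquad\cD=\bigoplus_{\mathsf m}\mathsf m\,\cO(S).
\]
Here $\mathsf m$ runs over the PBW monomials in $y^\alpha_{[j]}$, $j\geq0$, and $q^i_{[j]}$, $j\geq1$.
\end{lemma}
\begin{proof}
Functions on $S$ are cocycles, so the spectral sequence of Step~4 is $\cO(S)$-linear. Its initial term is obtained from the one for $U$ by the faithfully flat base change $\cO(X)\to\cO(S)$. The same then holds for every term, so $\gr\cD=\cO(S)\otimes_{\cO(X)}\gr\V_X$. This gives the second inclusion, and simplicity of $\V$ gives the first.

Write the symbols of $\tau_i,\tilde\psi,\tilde\psi^*,\eta^\pm$ as $\cO(S)$-linear combinations of elements of $\gr\V_X$ that have the same filtration degree, $L$-weight, ghost number and fermion number. Among these elements, choose a set whose linear parts in $\tau_i,\tilde\psi,\tilde\psi^*,\eta^\pm$ form a basis at the generic point of $S$. After shrinking $X$, they form a basis everywhere, and so freely generate the differential algebra $\gr\cD$ over $\cO(J_\infty S)$. Their lifts $y^\alpha$ give the decomposition of $\cD$. The decomposition of $\V_X$ follows by faithful flatness.
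\end{proof}

\subsection{The degeneration}
We now fix $f$. Let $f^*$ be a nonzero homogeneous polynomial in $\beta$, of degree $n$, whose character is opposite to that of $f$. In case (a), take $f^*=1$. Identify $T^*S$ with the part of $\mu^{-1}(0)$ lying over $S$, and choose $(s,\pi)\in T^*S$ with
\[
(ff^*)(s,\pi)\neq0 .
\]
In case (a), take $\pi=0$. In case (b), such a point exists because $\mu^{-1}(0)$ is irreducible and neither $f$ nor $f^*$ vanishes identically on it. Normalize $q^i(s)=0$, and let $\pi_i$ be the components of $\pi$.

\begin{proposition}\label{prop:degeneration}
The vertex algebra $\V$ has a free field degeneration.
\end{proposition}
\begin{proof}
Put $\hat q^i=\eps^{-1}q^i$ and $\hat\tau_i=\eps\tau_i-\eps^{-1}\pi_i$. Let $\cL_\cD\subset\cD[\eps^{\pm1}]$ be spanned by the PBW monomials in the modes of $\hat q^i$, $\hat\tau_i$ and the odd generators, applied to the ring $\cO(S)[\eps,\eps^{-1}\mathfrak m_s]$. The operator products of the $\hat\tau_i$ with each other have singular parts divisible by $\eps^2$. So $\cL_\cD$ is a free field degeneration of $\cD$, and $\cF=\cL_\cD/\eps\cL_\cD$ is generated by $\hat q^i,\hat\tau_i,\tilde\psi,\tilde\psi^*,\eta^\pm$.

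Set $\cL=\cL_\cD\cap\V[\eps^{\pm1}]$. Then $\cL/\eps\cL\subset\cF$, and we must show that this subalgebra contains the generators.

Let $a\in\V$ have $L$-weight $l$. Each of its PBW monomials contains at most $l$ modes of the $\tau_i$, and $\eps^2\tau_i=\pi_i+\eps\hat\tau_i$. Hence $\eps^{2l}a\in\cL$. Suppose that $a$ has ghost and fermion number zero. Then the monomials with exactly $l$ such modes make up the function $\bar a$ on $T^*S$, so
\begin{equation}\label{eq:leading}
\eps^{2l}a\equiv\bar a(s,\pi)+\eps\,(D_{(s,\pi)}\bar a)(\hat q,\hat\tau)\pmod{\eps^2\cL_\cD}.
\end{equation}

In case (a), the operator $f_{(-1)}$ acts on $\cF$ by the nonzero scalar $f(s)$. A sufficiently high power of it moves any given element of $\V_X$ into $\V$ \cite[Lemma 3.7]{ADS}. Applying this to $q^i$ and $y^\alpha$, and rescaling by powers of $\eps$, gives all the generators.

In case (b), the locus $ff^*\neq0$ in $\mu^{-1}(0)$ is a smooth affine open set with closed orbits, and its quotient is open in $T^*X$. Hence the differentials of the elements of $P^G$ span the cotangent space of $T^*S$ at $(s,\pi)$. By \eqref{eq:harmonic} and \eqref{eq:leading}, we obtain all $\hat q^i$ and $\hat\tau_i$. Next, let $a$ be an invariant in $P^{\mathrm{har}}\otimes\langle\psi\rangle$ or $P^{\mathrm{har}}\otimes\langle\psi^*\rangle$, of degree $l$ in $\beta$. The same count shows that $\eps^{2l}a$ reduces to the value of this covariant at $(s,\pi)$, a linear combination of the $\tilde\psi$ or the $\tilde\psi^*$. Every value occurs, because the orbit is closed in the open set above and its stabilizer acts trivially on $W_1$.
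\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}(1)]
Combine Lemma~\ref{lem:selfdual}, Proposition~\ref{prop:degeneration} and Theorem~\ref{th:finite}. If $H$ is finite, then $\cD$ has ghost number zero, and hence so does $\V$.
\end{proof}

\section{Reduction modulo \texorpdfstring{$p$}{p} and the associated variety}\label{sec:modp}

It remains to prove that \eqref{eq:symbol} is injective. Let $v_0$ be an even relative cocycle, homogeneous of positive weight, with $\bar v_0\in\sqrt{I_0}$. Since $R_\V$ is finitely generated, it suffices to show that $\chi(v_0)=0$ for every algebra homomorphism $\chi\colon R_\V\to\C$. All the choices of Section~\ref{sec:local} can be made over $\overline{\mathbb Q}$, and we may assume that $v_0$ and $\chi$ are defined over $\overline{\mathbb Q}$.

Fix homogeneous generators $a_1,\dots,a_h$ of $P^G$ of positive degree, and let $v_1,\dots,v_h$ be their harmonic components. These are relative cocycles with $\bar v_i\equiv a_i$ modulo $I_0$.

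\subsection{Integral forms}
Choose a number field containing $\mathrm i$ over which all these data are defined. Let $\Lambda$ be its ring of integers with a nonzero integer inverted. We enlarge this integer finitely many times without comment. In particular, our varieties, \'etale maps, representations, the $v_i$, and the relations just stated are defined over $\Lambda$.

Each of $C$, $C(U)$, $C(\Gamma\times S)$, $\cD^+$, $\cD$, $\V_X$ and $\cL_\cD$ has a $\Lambda$-form, spanned by PBW monomials applied to integral functions. These forms are vertex $\Lambda$-algebras. Indeed, straightening a word uses only binomial coefficients, finitely many operator products of generators, and Taylor coefficients in \'etale coordinates. The forms are finitely generated, so different choices of generators give the same form once $\Lambda$ is large enough. For the same reason, the tensor decomposition of Proposition~\ref{prop:local} holds over $\Lambda$. Put
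\[
\V_\Lambda=\V\cap\cD_\Lambda,\qquad\cL_\Lambda=\cL\cap\cL_{\cD,\Lambda}.
\]
We may assume that $\cL_\Lambda/\eps\cL_\Lambda=\cF_\Lambda$, that $[v_i]\in\V_\Lambda$ and $\chi(v_i)\in\Lambda$, and that $(ff^*)(s,\pi)$ is a unit.

Let $k=\Lambda/\mathfrak p$ be a residue field of characteristic $p$. \emph{All statements below hold for all but finitely many $\mathfrak p$.} By Lemma~\ref{lem:descent}, $\V_k\subset\V_{X,k}\subset\cD_k$. The $p$-th powers of functions are central, and $S\to X$ is \'etale, so the same lemma gives
\begin{equation}\label{eq:frobenius}
\cD_k=\cO(S_k)^p\otimes_{\cO(X_k)^p}\V_{X,k}.
\end{equation}

Let $x^\alpha$ run over the coordinates $\gamma^i,\beta^i$ of $T^*W_0$. The vectors $(x^\alpha_{[j]})^p\vac$, $j\geq0$, are central in $C(\Gamma\times S)_k$. The center of a tensor product is the tensor product of the centers, and a $bc$ system has trivial center. Hence, for central $\zeta\in C(\Gamma\times S)_k$,
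\begin{equation}\label{eq:rho-central}
\rho(\zeta)\in Z(\cD_{S,k}),\qquad\rho(\zeta\cdot u)=\rho(\zeta)\cdot\rho(u),\qquad\rho(T^{(j)}\zeta)=T^{(j)}\rho(\zeta).
\end{equation}

\subsection{A central element}
Put $\zeta_0=\rho\bigl((ff^*)^p\bigr)\in Z(\cD_k)$, where the power is taken in $P$. It is not a zero divisor, since its symbol is not.

\begin{lemma}\label{lem:central}
The element $\zeta_0$ is the reduction of an element of $\V_\Lambda$ of $L$-weight $pn$ and of ghost and fermion number zero. Moreover, $\V_k[\zeta_0^{-1}]=\V_{X,k}[\zeta_0^{-1}]$.
\end{lemma}
\begin{proof}
Define $\vartheta\in\g^*$ by $J^\xi_{(0)}f=\vartheta(\xi)f$. There is an invariant $\beta\gamma$-bilinear $K$ with $J^\xi_{(1)}K=\vartheta(\xi)$. In case (a), take $K=0$. In case (b), the trace form of $W_0$ is nondegenerate on the center of $\g$, and we take the $\beta\gamma$-part of a suitable central current. Then
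\[
df=c^\vartheta f,\qquad df^*=-c^\vartheta f^*,\qquad dK=\partial c^\vartheta .
\]
Put $K^\pm(z)=\sum_{\pm j>0}K_{(-j)}z^j/j$, so that $[d,K^+(z)+K^-(z)]=c^\vartheta(z)-c^\vartheta_{(-1)}$. Let $\mathsf f$ and $\mathsf f^*$ be the constant terms of
\[
e^{-pK^+(z)}f(z)^p\,e^{-pK^-(z)}\qquad\text{and}\qquad e^{pK^+(z)}f^*(z)^p\,e^{pK^-(z)} .
\]
Then $[d,\mathsf f]=p\,c^\vartheta_{(-1)}\mathsf f$ and $[d,\mathsf f^*]=-p\,c^\vartheta_{(-1)}\mathsf f^*$. Thus $\mathsf f^*\mathsf f$ commutes with $d$, and it preserves the relative complex of $U$.

Let $u$ be $\vac$ or a cocycle representing one of a fixed finite set of generators of $\V_{X,\Lambda}$ of $L$-weight at most one. For large $p$, the vector $\mathsf fu$ has no pole along $f=0$, so $u'=\mathsf f^*\mathsf fu$ is a relative cocycle in $C$.

On vectors of $L$-weight at most one, $e^{\pm pK^-(z)}\equiv1$ modulo $p$. On the same vectors, $f(z)^p$ and $f^*(z)^p$ have poles of order at most $pn+1<p^2$, and their polar parts are divisible by $p$. The coefficients of $z^j$ in $e^{\pm pK^+(z)}$ are $p$-integral for $j<p^2$. It follows that $u'$ is $p$-integral and
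\[
u'\equiv(ff^*)^p\cdot u\pmod p .
\]
The class $[u']$ is then $p$-integral in $\cD$ and reduces to $\zeta_0\cdot[u]$. In case (a), this holds because $[u']=(f^p)_{(-1)}[u]$ with $f\in\cO(X)$. In case (b), it follows from \eqref{eq:rho-central}, because $\cD=\cD^+$. After clearing denominators prime to $p$, we see that $\zeta_0$ and all the $\zeta_0\cdot[u]$ lie in $\V_k$.
\end{proof}

\subsection{The module attached to a point}
For a vector $v$, write $v^N=(v_{(-1)})^N\vac$.

\begin{proposition}\label{prop:module}
There are an algebraically closed field $\Omega\supset k$, a scalar $\lambda\in\Omega^\times$, a $\V_k$-module $M$ over $\Omega$, and a nonzero $m\in M$ with the following properties.
\begin{enumerate}[label=\textup{(\arabic*)}]
\item The map $u\mapsto Y(u,t)m$ is moderate.
\item If $v\in\{v_0,\dots,v_h\}$ has weight $\Delta$, then for all $N$,
\[
Y([v^N],t)m\in t^{-2N\Delta}\bigl((\lambda^{2\Delta}\chi(v))^Nm+tM[[t]]\bigr).
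\]
\item Each $\zeta\in Z(\V_k)$ acts by a scalar series $\zeta(t)\in\Omega((t))$, which is zero if $\zeta$ is odd, and $\zeta_0(t)\neq0$.
\end{enumerate}
\end{proposition}
\begin{proof}
Define $w_\Delta\in\V_\Delta$ by $(w_\Delta,\cdot)=\chi|_{\V_\Delta}$. Its components have $L$-weight at most $2\Delta$, so $\eps^{4\Delta}w_\Delta\in\cL$. Therefore
\[
w=\sum_\Delta\eps^{6\Delta}w_\Delta
\]
lies in the $\eps$-adic completion of $\cL$, and $w\equiv\vac$ modulo $\eps$. By \eqref{eq:whittaker}, for homogeneous $a\in\V$,
\begin{equation}\label{eq:eigen}
a_jw=0\quad(j>\Delta_a),\qquad a_{\Delta_a}w=(\mathrm i\eps^3)^{2\Delta_a}\chi(a)\,w .
\end{equation}
So $w$ generates an $\cL_\Lambda$-module $M_\Lambda$ without $\eps$-torsion.

The quotient $M_\Lambda/\eps M_\Lambda$ is a cyclic $\cF_\Lambda$-module. By Lemma~\ref{lem:free}, we may assume that it is flat over $\Lambda$. Then $M_k=M_\Lambda\otimes_\Lambda k$ has no $\eps$-torsion, so it embeds in the $\V_k[\eps^{\pm1}]$-module $M'=M_k[\eps^{-1}]$. Reduction modulo $\eps$ gives a homomorphism $M_k\to\cF_k$ sending $w$ to $\vac$. By Lemma~\ref{lem:central} and \eqref{eq:leading}, the element $\eps^{2pn}\zeta_0$ maps to the nonzero scalar $(ff^*)(s,\pi)^p$ in $\cF_k$. Hence $(\zeta_0)_{(-1)}$ is not nilpotent on $M'$.

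Let $\mathsf Z$ be the supercommutative algebra of operators on $M'$ generated by $\eps^{\pm1}$ and the modes of $Z(\V_k)$. Choose a minimal prime $\mathfrak q$ of $\mathsf Z$ not containing $(\zeta_0)_{(-1)}$. The localization $M'_{\mathfrak q}$ is nonzero, since $\mathsf Z$ acts faithfully on the generator $w$. If $w$ lay in $\mathfrak qM'_{\mathfrak q}$, we would have $M'_{\mathfrak q}=\mathfrak nM'_{\mathfrak q}$ for a finitely generated ideal $\mathfrak n\subset\mathfrak q\mathsf Z_{\mathfrak q}$. This is impossible, because $\mathfrak n$ is nilpotent.

Let $\Omega$ be an algebraic closure of the residue field of $\mathfrak q$, and put $M=\Omega\otimes_{\mathsf Z}M'$. Let $m$ and $\lambda$ be the images of $w$ and $\mathrm i\eps^3$. Then $m\neq0$ and (3) holds. Properties (1) and (2) hold for $w$ in characteristic zero, by Lemma~\ref{lem:moderate} and \eqref{eq:eigen}, and they pass to $m$.
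\end{proof}

\subsection{The loop}
Put $\K=\bigcup_{p\nmid l}\Omega((t^{1/l}))$ and $M_\K=\bigcup_{p\nmid l}M((t^{1/l}))$. The field $\K$ is the maximal tame extension of $\Omega((t))$, so every polynomial of degree less than $p$ splits over it. The Hasse derivatives $\partial^{(j)}t^r=\binom rjt^{r-j}$ are defined on $\K$ and increase $\pol$ by at most $j$. Linear maps from $C_k$ to $M_\K$ will be extended $\K$-linearly.

\begin{proposition}\label{prop:loop}
There are a point $\bx=(\bx^\alpha)\in\mu^{-1}(0)(\K)$ and a moderate map $\Psi\colon C_k\to M_\K$ such that
\begin{align}
\Psi\bigl((x^\alpha_{[j]})^pu\bigr)&=(\partial^{(j)}\bx^\alpha)^p\,\Psi(u)
&&(u\in C_k,\ j\geq0),\label{eq:psi1}\\
\Psi(g\,v_i^N)&=Y([v_i^N],t)m
&&(g\in G(\K[[z]]),\ N\geq0).\label{eq:psi2}
\end{align}
\end{proposition}
\begin{proof}
Start with $\Psi_0(u)=Y(u,t)m$ on $\V_k$. It satisfies $\Psi_0(\zeta\cdot u)=\zeta(t)\Psi_0(u)$ for central $\zeta$. By Lemma~\ref{lem:central} and \eqref{eq:frobenius},
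\[
\cD_k[\zeta_0^{-1}]=\cO(S_k)^p\otimes_{\cO(X_k)^p}\V_k[\zeta_0^{-1}],
\]
and the same formula holds for the centers. The extension $\cO(S_k)^p/\cO(X_k)^p$ is finite \'etale of degree less than $p$. So $\zeta\mapsto\zeta(t)$ extends to a $\K$-valued character of the center of $\cD_k[\zeta_0^{-1}]$, and $\Psi_0$ extends linearly over this character. We still have $(T^{(j)}\zeta)(t)=\partial^{(j)}\zeta(t)$, by uniqueness of \'etale lifts of homomorphisms to $\K[[z]]$.

Every element of $\cD_k$ is a finite sum of elements $\zeta\cdot a$, with $\zeta$ central in $\cD_k[\zeta_0^{-1}]$ and $a\in\V_k$. By \eqref{eq:central}, $(\zeta\cdot a)_{[j]}=\sum_iT^{(i)}\zeta\cdot a_{[j-i]}$. Since $\pol\partial^{(i)}\zeta(t)\leq\pol\zeta(t)+i$, the map $\Psi_0$ is moderate on $\cD_k$.

The map $\cD_k\to\cD^+_k$ sends $\eta^+_{[j-1]}$ to $j\,\eta_{[j]}$. Its kernel is spanned by the monomials containing some $\eta^+_{[j-1]}$ with $p\mid j$. These are multiples of odd central elements, so $\Psi_0$ kills them. Thus $\Psi_0$ descends to the image. Extend it to $\cD^+_k$ by zero on the monomials containing some $\eta_{[j]}$ with $p\mid j$, including $j=0$. A word of length $\ell$ and depth $j$ in a finite subset of $\cE(\h)_k$ is a combination of monomials with $O(\ell)$ factors and depth at most $j+O(\ell)$. Hence the extension is moderate.

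By Lemma~\ref{lem:moderate}(2), $\Psi=\Psi_0\circ\rho$ is moderate. For a fixed integral cocycle $u$, \eqref{eq:gauge} is a polynomial identity over $\Lambda$ in the coefficients of $g$. It therefore holds over $\K$, which gives \eqref{eq:psi2}.

The central vector $\zeta^\alpha=(x^\alpha_{[0]})^p\vac$ satisfies $T\zeta^\alpha=0$ and $T^{(pj)}\zeta^\alpha=(x^\alpha_{[j]})^p\vac$. So the series $\rho(\zeta^\alpha)(t)$ has zero derivative, and it equals $(\bx^\alpha)^p$ for some $\bx^\alpha\in\K$. Now \eqref{eq:psi1} follows from \eqref{eq:rho-central} and the identity $\partial^{(pj)}(\bx^\alpha)^p=(\partial^{(j)}\bx^\alpha)^p$.

It remains to show that $\mu(\bx)=0$. For $\xi\in\g_k$, the operator
\[
(\widehat J^\xi_{(-1)})^p-\widehat J^{\xi^{[p]}}_{(-p)}
\]
commutes with all modes of the generators of $C_k$. It therefore sends $\vac$ to a polynomial $u$ in the $(x^\alpha_{[j]})^p$. Since $u$ has weight $p$, only $j=0$ occurs. Thus $u=\bar u=\pm\langle\mu,\xi\rangle^p$. On the other hand, $u$ is a coboundary, so $\Psi(u)=0$. By \eqref{eq:psi1}, $\langle\mu(\bx),\xi\rangle^pm=0$.
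\end{proof}

\subsection{The choice of gauge}
We need a version of semistable reduction in geometric invariant theory; compare \cite{Mu}.

\begin{lemma}\label{lem:semistable}
For all but finitely many $\mathfrak p$, and for every $\Omega$, the following holds. If $\mathbf y\in T^*W_0(\K)$ satisfies $\pol a_i(\mathbf y)\leq0$ for $1\leq i\leq h$, then $\pol(g\mathbf y)\leq0$ for some $g\in G(\K)$.
\end{lemma}
\begin{proof}
The assertion is a first-order statement about valued fields over $\Lambda$. Suppose that it fails for infinitely many $\mathfrak p$. By \L o\'s's theorem, it then fails in a nonprincipal ultraproduct $\K'$ of the corresponding fields. This is an algebraically closed, nontrivially valued field of residue characteristic zero. Let $(\mathfrak o,\mathfrak m)$ be its valuation ring, and let $\mathbf y$ be a counterexample.

Let $B\subset\K'(G)$ be the $\mathfrak o$-algebra generated by the coordinates of $g\mapsto g\mathbf y$. If $1\in\mathfrak mB$, then $1=\sum c_jF_j(g\mathbf y)$, with $c_j\in\mathfrak m$ and polynomials $F_j\in P$ defined over our number field. Applying the Reynolds operator, we may take the $F_j$ invariant. Then $F_j(\mathbf y)\in\mathfrak o$, so $1\in\mathfrak m$, which is absurd.

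Hence the valuation extends to a valuation of $\K'(G)$ that is nonnegative on $B$. The required $g$ thus exists over a valued extension of $\K'$. An algebraically closed, nontrivially valued field is existentially closed among valued fields \cite{Ro}. So $g$ exists over $\K'$, a contradiction.
\end{proof}

Put
\[
\sigma=\max\Bigl\{1,\ \frac{\pol a_1(\bx)}{\deg a_1},\dots,\frac{\pol a_h(\bx)}{\deg a_h}\Bigr\}.
\]
For large $p$ we have $t^\sigma\in\K$. Lemma~\ref{lem:semistable}, applied to $t^\sigma\bx$, gives $g\in G(\K)$ such that
\[
\mathbf y:=g\bx=t^{-\sigma}(\mathbf y_0+\text{higher powers of }t),\qquad\mathbf y_0\in\mu^{-1}(0)(\Omega).
\]
If $\sigma>1$, then $a_i(\mathbf y_0)\neq0$ for some $i\geq1$.

Let $\hat g=\sum_i\partial^{(i)}g\,z^i\in G(\K[[z]])$ be the Taylor series of $g$, and put $\Phi=\Psi\circ\hat g^{-1}$. For the column $x=(x^\alpha)$ we have
\begin{equation}\label{eq:conjugate}
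\hat g^{-1}x_{[j]}\,\hat g=\sum_{i\geq0}(\partial^{(i)}g)\,x_{[j-i]},
\end{equation}
and similarly for the fermions and ghosts. Since $\pol\partial^{(i)}g\leq\pol g+i$ in every representation, $\Phi$ is again moderate on words in the free generators.

For $p>2$, taking $p$-th powers is additive on linear combinations of bosonic modes. Also $(x^\alpha_{[j]})^p=0$ on $C_k$ for $j<0$. By \eqref{eq:conjugate} and the Leibniz rule, $\Phi$ therefore satisfies \eqref{eq:psi1} with $\mathbf y$ in place of $\bx$. Equivalently, if
\[
\check x^\alpha_j=x^\alpha_{[j]}-\partial^{(j)}\mathbf y^\alpha\qquad(j\geq0),
\]
then $\Phi$ vanishes on the image of every $(\check x^\alpha_j)^p$.

\subsection{The leading coefficient}
\begin{proposition}\label{prop:leading}
Let $v\in\{v_0,\dots,v_h\}$ have weight $\Delta$. Then
\[
\bar v(\mathbf y_0)=
\begin{cases}
\lambda^{2\Delta}\chi(v),&\sigma=1,\\
0,&\sigma>1.
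\end{cases}
\]
\end{proposition}
\begin{proof}
Put $\mathsf A=v_{(-1)}-\bar v(\mathbf y_0)t^{-2\sigma\Delta}$, an operator on $\K\otimes_kC_k$. By \eqref{eq:psi2}, Proposition~\ref{prop:module}(2) and the binomial formula, the coefficient of $t^{-2\sigma\Delta N}$ in $\Phi(\mathsf A^N\vac)$ is
\[
\bigl(\lambda^{2\Delta}\chi(v)-\bar v(\mathbf y_0)\bigr)^Nm\quad(\sigma=1),\qquad
\bigl(-\bar v(\mathbf y_0)\bigr)^Nm\quad(\sigma>1).
\]
It suffices to prove that $\pol\Phi(\mathsf A^N\vac)<2\sigma\Delta N$ for some $N$.

Use the $\K$-basis of monomials in the $\check x^\alpha_j$ and the odd creation operators. Give $\check x^\alpha_j$ the weight $j+\frac12$ of $x^\alpha_{[j]}$. For a monomial $\mathsf m$ and $r\in\K$, define the \emph{degree} of $r\,\mathsf m$ to be $\pol r$ plus the weight of $\mathsf m$.

The operator $v_{(-1)}$ is a sum of normally ordered products of modes, each of total weight $\Delta$. Each product has at most $2\Delta$ factors, because $v$ lies in the relative complex. Substitute $x^\alpha_{[j]}=\check x^\alpha_j+\partial^{(j)}\mathbf y^\alpha$ for $j\geq0$. Replacing a mode by the scalar $\partial^{(j)}\mathbf y^\alpha$ increases the degree by at most $\sigma-\frac12$. If $2\Delta$ modes are replaced, the total weight forces all their indices $j$ to be zero. These terms add up to the scalar $\bar v(\mathbf y)$, whose term in $t^{-2\sigma\Delta}$ has been subtracted in $\mathsf A$. Hence, for some $\delta>0$, the operator $\mathsf A$ increases degrees by at most $2\sigma\Delta-\delta$.

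Thus $\mathsf A^N\vac$ is a sum of terms $r\,\mathsf m$ of degree at most $(2\sigma\Delta-\delta)N$. Each $\mathsf m$ has weight at most $N\Delta$, since this is true in the unshifted basis. If $\Phi(\mathsf m)\neq0$, no factor of $\mathsf m$ is repeated $p$ times. Then $\mathsf m$ has a bounded number of factors of each weight, so it has $O(\sqrt N)$ factors.

Since $\Phi$ is moderate on words in the free generators and $\pol\partial^{(j)}\mathbf y^\alpha\leq j+\sigma$, the number $\pol\Phi(\mathsf m)$ is at most the weight of $\mathsf m$ plus $O(\sqrt N)$. Therefore
\[
\pol\Phi(\mathsf A^N\vac)\leq(2\sigma\Delta-\delta)N+O(\sqrt N),
\]
where the implied constant depends on $p$ but not on $N$. For large $N$, this is less than $2\sigma\Delta N$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}(2)]
Since $\mu(\mathbf y_0)=0$, we have $\bar v_i(\mathbf y_0)=a_i(\mathbf y_0)$ for $i\geq1$. If $\sigma>1$, one of these values is nonzero, contrary to Proposition~\ref{prop:leading}. Hence $\sigma=1$, and
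\[
\lambda^{2\Delta}\chi(v_0)=\bar v_0(\mathbf y_0)=0\qquad\text{in }\Omega .
\]
Thus $\chi(v_0)\in\mathfrak p$ for all but finitely many $\mathfrak p$, so $\chi(v_0)=0$. This proves that \eqref{eq:symbol} is injective. Surjectivity was noted after \eqref{eq:harmonic}.
\end{proof}

\section{Applications to gauge theories}\label{sec:applications}

\subsection{Generically free actions}
\begin{corollary}
Assume \eqref{eq:anomaly}, and suppose that $G$ acts freely, with closed orbits, on a nonempty open subset of $W_0$. Then $H^{\infty/2+0}(\widehat\g_{-\kappa_\g},\g,\cA)$ is finitely strongly generated and quasi-lisse, with associated variety $T^*W_0\ssslash_0G$. In particular, \cite[Conjecture 5.19]{ADS} holds.
\end{corollary}
\begin{proof}
This is case (a) of Theorem~\ref{th:main} with $H=1$.
\end{proof}
For semisimple $G$ with finite generic stabilizer, generic orbits are closed by Popov's criterion. If also $W_1=0$, condition \ref{B1} is vacuous. So \eqref{eq:higgs} holds for every four-dimensional conformal gauge theory with matter $T^*W_0$ whose semisimple gauge group has finite generic stabilizer in $W_0$.

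\subsection{Connected generic stabilizers}
\begin{corollary}\label{cor:connected}
Assume \eqref{eq:anomaly}. If generic orbits in $W_0$ are closed and $H$ is connected, then the conclusions of Theorem~\ref{th:main} hold.
\end{corollary}
\begin{proof}
The group $H$ is reductive, and $W_0$ is the sum of $\g/\h$ and a trivial $H$-module. For the differential $\xi$ of a cocharacter of $H$, \eqref{eq:anomaly} gives $\tr_\h(\xi^2)+\tr_{W_1}(\xi^2)=0$. Both terms are nonnegative, so a maximal torus of $H$ acts trivially on $\h\oplus W_1$. Hence $H$ is a torus, and \ref{B1} holds.
\end{proof}

\begin{corollary}
Let $\mathfrak t\subset\g$ be a Cartan subalgebra with Weyl group $W_\g$. The chiral algebra of $\mathcal N=4$ super Yang--Mills theory, given by $W_0=\g$ and $W_1=0$, is simple, finitely strongly generated and quasi-lisse, and
\[
X_\V\cong(\mathfrak t\times\mathfrak t^*)/W_\g .
\]
\end{corollary}
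\begin{proof}
Regular semisimple orbits are closed, and their stabilizers are generically maximal tori. So Corollary~\ref{cor:connected} applies. The quotient of the reduced commuting variety by $G$ is $(\mathfrak t\times\mathfrak t^*)/W_\g$ by \cite{Ri,J}.
\end{proof}

\subsection{Quiver gauge theories}
\begin{corollary}
Let $W_0$ be the space of framed representations of a quiver, with $G=\prod_iGL_{n_i}$. Suppose that $\mu^{-1}(0)$ is irreducible of dimension $2\dim W_0-\dim G$. Then, for every $W_1$ satisfying \eqref{eq:anomaly}, the relative BRST cohomology vanishes in nonzero degrees. The vertex algebra $\V$ is simple and quasi-lisse, and $X_\V$ is the affine Nakajima quiver variety.
\end{corollary}
\begin{proof}
Over a dense open subset of $W_0$, the variety $\mu^{-1}(0)$ has dimension $2\dim W_0-\dim G+\dim H$. So $H$ is finite. The stabilizer of a framed representation is open in an affine space, hence connected. Thus $H=1$, and case (b) applies.
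\end{proof}

\begin{remark}
A combinatorial sufficient condition for the hypothesis is given in \cite{CB}. For example, let $G=GL_n$, $M\geq2n$, and
\[
W_0=(\C^n)^{\oplus M},\qquad W_1=(\C^n)^{\oplus(M-2n)}\oplus{\det}^{\oplus2}.
\]
Then $X_\V$ is the nilpotent orbit closure $\overline{\mathbb O}_{[2^n,1^{M-2n}]}\subset\mathfrak{sl}_M$.
\end{remark}

\end{document}
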